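\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem*{mainthmA}{Theorem A}
\newtheorem*{mainthmB}{Theorem B}
\newtheorem*{mainthmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\out}{\textup{Out}(F_r)}
\newcommand{\os}{\mathcal{X}_r}
\newcommand{\ros}{\mathcal{RX}_r}
\newcommand{\U}{\mathcal{U}^*}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\len}{\operatorname{len}}
\newcommand{\br}{\operatorname{br}}
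\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title[An ergodic geodesic flow on reduced Outer Space]{An ergodic geodesic flow on the $\out$-quotient of reduced Outer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masur and Veech proved that the Teichm\"uller geodesic flow is ergodic for a finite measure in the Lebesgue class. We prove the corresponding theorem for reduced Outer Space with the Lipschitz metric, in every rank $r\geq 3$. The flow is the Hamiltonian flow of the Lipschitz norm, with a fair coin tossed wherever the space branches. We show that its Liouville measure is finite modulo $\out$ and that it is exponentially mixing. We deduce a prime geodesic theorem: the closed orbits of length at most $L$, each weighted by the probability of its coin tosses, have total weight asymptotic to $e^{(3r-4)L}/((3r-4)L)$. Almost all of this weight is carried by axes of principal fully irreducible outer automorphisms. The appendix shows that the quotient of unreduced Outer Space has infinite volume.
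\end{abstract}

\maketitle

\section{Introduction}

\subsection{The geodesic flow on Outer Space}

Much of what is known about typical measured foliations, and about the number of pseudo-Anosov mapping classes, rests on the following theorem.

\begin{thm}[\cite{Mas82,Vee82}]\label{t:MV}
The Teichm\"uller geodesic flow on the unit cotangent bundle of the moduli space of a closed surface preserves a finite measure in the Lebesgue class, and is ergodic for this measure.
\end{thm}

Algom-Kfir and Pfaff \cite{AKP18} raised the problem of finding an $\out$-invariant ergodic geodesic flow on Outer Space. As evidence that one might exist, they proved a topological statement about reduced Outer Space $\ros$, the space of marked metric graphs of rank $r$ and volume one with no separating edge.

\begin{thm}[\cite{AKP18}]\label{t:AKP}
Some Lipschitz geodesic fold ray in $\ros$ has dense image in $\ros/\out$.
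\end{thm}

Later work has described typical rays by means of random walks on $\out$ \cite{NPR14,KMPT22}, and has organized periodic geodesics into strata and automata \cite{AKKP19,GP20,AHLP24,Pfa24}. To our knowledge, no analogue of Theorem \ref{t:MV} has been found. The absence of a flow, and of a local structure from which to build one, is discussed in \cite[\S1]{KP18}.

We construct a flow and a measure directly from the Lipschitz metric and prove the analogue. The objects in the statement are described in \S\ref{ss:cot}. Throughout the paper, $r\geq3$ and $\Gamma$ is any finite index subgroup of $\out$, for instance $\out$ itself.

\begin{mainthmA}
The unit cotangent bundle of $\ros/\Gamma$ has finite Liouville measure. Almost every orbit of the geodesic flow is a bi-infinite Lipschitz geodesic fold line in $\ros$. Modulo $\Gamma$, the flow preserves the Liouville measure and is ergodic, and in fact mixing.
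\end{mainthmA}

\begin{rk}\label{r:main}
\begin{enumerate}
\item By Birkhoff's theorem, almost every orbit equidistributes in the unit cotangent bundle of $\ros/\Gamma$, both forward and backward. In particular it is dense in $\ros/\Gamma$ in both directions. So the behavior in Theorem \ref{t:AKP} is typical, and it holds for lines as well as rays.
\item Outer Space is not a manifold, and a geodesic that meets a codimension one face may have two equally natural continuations. The flow therefore acts on a space of orbits, as does the flow of Ballmann and Brin on a polyhedron \cite{BB95}.
\item The passage to $\ros$ is necessary. The Liouville measure over the quotient of the full Outer Space $\os$ is infinite (\S\ref{s:app}).
\end{enumerate}
\end{rk}

\subsection{The unit cotangent bundle}\label{ss:cot}

The unit tangent bundle proposed in \cite{AKP18} consists of a metric graph together with the germ of a fold. We work with covectors, which carry more information. In a top-dimensional simplex, the Lipschitz metric comes from an asymmetric norm. Its dual unit ball is a polytope of edge weights, with one facet for each turn of the graph. Thus a generic unit covector consists of a trivalent metric graph, a turn, and a system of edge weights giving that turn weight zero. We write $\U$ for the space of these covectors over $\ros$, and $\mu$ for its Liouville measure. The image of $\mu$ in $\ros$ is a multiple of the Holmes--Thompson volume of the Lipschitz metric.

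Hamilton's equations say: fold the distinguished turn. This continues until an edge collapses and the orbit meets a codimension one face, which we call a \emph{wall}. A wall lies in two or three top-dimensional simplices of $\ros$, and we call it \emph{double} or \emph{triple} accordingly. Generically, each of these simplices has exactly one outgoing unit covector with a given restriction to the wall. At a double wall the orbit passes into the other simplex. At a triple wall it passes into each of the other two with probability $\frac12$. This is the rule of \cite{BB95}.

Let $\Omega$ be the space of parametrized bi-infinite orbits, let $\Phi_t$ be translation of the parameter, and let $\pi\colon\Omega\to\U$ record the covector at time zero. Together, $\mu$ and the coin tosses define a measure $m$ on $\Omega$ with $\pi_*m=\mu$. The flow in Theorem A is $(\Omega/\Gamma,m,\Phi_t)$. We write $\bar m$ and $\bar\mu$ for the normalized measures on $\Omega/\Gamma$ and $\U/\Gamma$.

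Avila, Gou\"ezel, and Yoccoz \cite{AGY06} strengthened Theorem \ref{t:MV}, for Abelian differentials, to exponential mixing. The same holds here. Once lengths and weights are normalized, each component of $\U$ is a product of two bounded convex polytopes. We measure H\"older norms $\|\cdot\|_\kappa$ on each component separately, using the Euclidean metric.

\begin{mainthmB}
For each $\kappa\in(0,1]$ there are $C,\delta>0$ such that, for all $\kappa$-H\"older functions $F_1,F_2$ on $\U/\Gamma$ and all $t\geq0$,
\[
\left|\int (F_1\circ\pi)\,(F_2\circ\pi\circ\Phi_t)\,d\bar m-\int F_1\,d\bar\mu\int F_2\,d\bar\mu\right|\leq Ce^{-\delta t}\|F_1\|_\kappa\|F_2\|_\kappa .
\]
\end{mainthmB}

\subsection{Closed geodesics}

The application that motivates \cite{AKP18} is counting. Eskin and Mirzakhani \cite{EM11} proved that the moduli space of genus $g$ has asymptotically $e^{hL}/(hL)$ closed geodesics of length at most $L$, where $h=6g-6$ is its dimension. The literal analogue for $\out$ is false. Kapovich and Pfaff \cite{KP18} showed that the number of conjugacy classes of fully irreducibles with stretch factor at most $e^L$ is doubly exponential in $L$.

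We show that the classical formula reappears when branching is taken into account, with the dimension of Outer Space as the exponent. For a closed orbit $o$ in $\Omega/\Gamma$, let $\len(o)$ be its least period and $\br(o)$ the number of triple walls that it crosses in one period.

\begin{mainthmC}
As $L\to\infty$,
\[
\sum_{\len(o)\leq L}2^{-\br(o)}\ \sim\ \frac{e^{(3r-4)L}}{(3r-4)L}.
\]
Moreover, outside a set of orbits contributing $O(e^{(3r-4-\delta)L})$ for some $\delta>0$, each $o$ is the projection of the axis of a principal fully irreducible $\varphi_o\in\Gamma$ with stretch factor $e^{\len(o)}$. These elements are pairwise nonconjugate in $\Gamma$.
\end{mainthmC}

We leave two questions open.

\begin{qst}
What is the Holmes--Thompson volume of $\ros/\out$?
\end{qst}

\begin{qst}
If the same flow is run in $\os$, does almost every orbit collapse a loop in finite time?
\end{qst}

\subsection{Outline}

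In \S\ref{s:liouville} we compute the flow inside a simplex and prove that $\mu$ is finite. In \S\ref{s:flow} we show that wall crossing preserves $\mu$. Passing from one wall to the next is a proper full fold, which acts on lengths and on weights by dual elementary matrices. This resembles Veech's zippered rectangles \cite{Vee82}, except that the lengths do not determine the next fold. The directed graph that records the possible folds is closely related to the train track automata of \cite{GP20,AHLP24,Pfa24}.

An orbit might perform infinitely many folds in finite time. This cannot happen in backward time, and finiteness of $\mu$ then excludes it almost surely in forward time. In \S\ref{s:rec} we deduce that folding is never trapped in a proper set of edges. We also prove that the directed graph is strongly connected modulo $\Gamma$, and that any given sequence of folds occurs after a waiting time with exponential tails. This last estimate uses an inequality of Kerckhoff \cite{Ker85} and an induction of the kind found in \cite{AGY06}; see also \cite{Fou20}.

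In \S\ref{s:mix} we store the coin tosses in an extra coordinate, induce on a small section as in \cite{AGY06}, and apply the abstract mixing theorem of that paper. This proves Theorems A and B. In \S\ref{s:count} we bound the closed orbits that miss the section and count the others by the method of Margulis \cite{Mar04}. This proves Theorem C.

\tableofcontents

\section{Definitions and background}

We put $n=3r-4$. For a nonnegative vector $q$, we write $|q|$ for the sum of its entries, $\|q\|$ for the largest entry, and $N(q)$ for the product of the entries. The largest entry of a matrix $M$ is $\|M\|$. The standard basis vectors are $\one_e$, and $\one$ is their sum. The positive constants $C$ and $\delta$ may change from line to line.

\subsection{Chambers and walls}

We refer to \cite{CV86} for Outer Space. A marked graph $G$ determines an open simplex $\sigma_G$ of length functions $\ell$ with $|\ell|=1$. The group $\out$ acts on the right, with finite stabilizers and finitely many orbits of simplices. It acts freely on a set of full measure in the top-dimensional simplices, and measures on quotients are defined using fundamental domains.

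A \emph{half-edge} is an oriented edge $a$, regarded as based at its initial vertex. Its reverse is $\bar a$. When used as an index, a half-edge stands for its underlying edge. A \emph{turn} is an unordered pair of distinct half-edges at one vertex.

\begin{df}[Chambers and walls]
Consider marked graphs of rank $r$ with no separating edge. Such a graph is a \emph{chamber} if it is trivalent. It is a \emph{wall} if one vertex has valence four and the others are trivalent.
\end{df}

A chamber has $n+1$ edges and a wall has $n$. A chamber has no loop edge and, since $r\geq3$, no triple edge. Collapsing an edge $e$ of a chamber $G$ gives a wall $G/e$.

Let $W$ be a wall, with half-edges $1,2,3,4$ at its four-valent vertex $v$. It has three trivalent blow-ups, $12|34$, $13|24$, and $14|23$. Only the new edge of $12|34$ can separate, and it does so exactly when no component of $W-v$ meets both $\{1,2\}$ and $\{3,4\}$. Each component of $W-v$ contains at least two of the four half-edges. So there are two cases. If $W-v$ is connected, then all three blow-ups are chambers and $W$ is \emph{triple}. Otherwise $W-v$ has two components, exactly two blow-ups are chambers, and $W$ is \emph{double}.

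\begin{lem}\label{l:triple}
Each vertex $v$ of a chamber $G$ is an endpoint of an edge $e$ for which $G/e$ is triple.
\end{lem}

\begin{proof}
Let $e$ join $v$ to $v'$, and suppose that $G/e$ is double. Removing the closed edge $e$ leaves two components $A$ and $B$. Since $e$ does not separate, each is attached to $v$ by one half-edge and to $v'$ by one half-edge. Since $r\geq3$, one of them, say $A$, contains a vertex. So the edge $a$ leading from $v$ into $A$ ends at a vertex of $A$. The other two half-edges at $v$ are joined, through $B$, $v'$, and $e$, in the complement of the closed edge $a$. By the description just given, $G/a$ is not double.
\end{proof}

\begin{lem}\label{l:gallery}
Any two chambers are joined by a sequence of chambers in which consecutive terms share a wall.
\end{lem}

\begin{proof}
Every chamber collapses to a marked rose. Fix a rose and a petal $x$. A chamber collapsing to this rose is obtained by replacing its vertex with a trivalent tree whose leaves are the $2r$ half-edges. Call the path from $x$ to $\bar x$ in this tree the \emph{trunk}. Its edges lie on a cycle, so they do not separate.

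Suppose that a subtree hanging from the trunk is not a single leaf. Collapse the edge attaching it, and blow up so that its two halves are attached to the trunk separately. This gives an adjacent chamber with a longer trunk. Repeating, we reach a \emph{comb}, in which every other leaf is attached directly to the trunk. All combs are chambers, and they are joined to each other by interchanging neighboring leaves. Hence all chambers that collapse to the given rose are joined to each other.

Finally, take a comb in which the half-edge $z$ is attached next to $x$. Collapse $x$, and all of the trunk except the edge splitting off $\{x,z\}$. The result is the rose obtained by sliding $z$ along $x$. By Nielsen's theorem, such slides connect all marked roses.
\end{proof}

\subsection{The Lipschitz metric}

The Lipschitz distance from one point of $\os$ to another is the logarithm of the least Lipschitz constant of a difference of markings. It is also the logarithm of the greatest factor by which a conjugacy class is stretched \cite{FM11}. Let $w_\alpha\in\RR^{E(G)}$ record how often an immersed loop $\alpha$ crosses each edge of $G$. The infinitesimal form of the metric at $\ell\in\sigma_G$ is the asymmetric norm \cite{AKB12}
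\begin{equation}\label{e:norm}
v\longmapsto\max_\alpha\frac{\pair{v}{w_\alpha}}{\pair{\ell}{w_\alpha}},\qquad \pair v\one=0 .
\end{equation}
Geodesics are directed: for $t\leq t'$, the distance from the point at time $t$ to the point at time $t'$ is $t'-t$.

\subsection{Train track maps}\label{ss:tt}

The following facts are used only in \S\ref{s:count}. See \cite{BH92,HM11} for the terminology. Let $f$ be a train track representative of $\varphi\in\out$ whose transition matrix has a positive power.
\begin{enumerate}
\item If $f$ has a periodic Nielsen path, then it has one of the form $\bar\alpha_1\alpha_2$, where $\alpha_1,\alpha_2$ are nontrivial legal paths forming an illegal turn \cite[Lemma 3.4]{BH92}.
\item If $f$ has no periodic Nielsen path and its local Whitehead graphs are connected, then $\varphi$ is an ageometric fully irreducible (the Full Irreducibility Criterion of \cite{Pfa13}). Its ideal Whitehead graph is then the disjoint union, over the periodic vertices with at least three gates, of the local Whitehead graphs with each gate identified to a point.
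\item An ageometric fully irreducible is \emph{principal} if its ideal Whitehead graph consists of $2r-3$ triangles \cite{AKKP19}. A principal element has only one periodic fold line, its \emph{axis} \cite[Theorem 4.7]{MP16}.
\end{enumerate}

\subsection{Perron-Frobenius theory}\label{ss:PF}

Let $\mS=\{\lambda\in\RR^n_{>0}:|\lambda|=1\}$, with the measure $d\lambda=d\lambda_1\cdots d\lambda_{n-1}$. Let $M$ be a nonnegative integer matrix of determinant $\pm1$. It acts on $\mS$ by $M\cdot\lambda=M\lambda/|M\lambda|$, with Jacobian $|M\lambda|^{-n}$. It follows that the measure $\pair\lambda y^{-n}d\lambda\,dy$ on $\mS\times\mS$ is preserved by the map $(M\cdot\lambda,y)\mapsto(\lambda,M^T\cdot y)$, and that
\begin{equation}\label{e:cone}
\int_{M\cdot\mS}\frac{d\lambda}{\pair\lambda y^{n}}=\frac1{(n-1)!\,N(M^Ty)} .
\end{equation}

The \emph{Hilbert metric} on $\mS$ is given by the norm $\max_i v_i/\lambda_i-\min_i v_i/\lambda_i$. The coordinates of two points at distance $\eps$ agree up to a factor $e^\eps$, so $\log|M\lambda|$ is $1$-Lipschitz. The action of $M$ does not expand this norm. If $M$ is positive, then it contracts the norm by a definite factor and has relatively compact image \cite{Bir57}.

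\section{Fold paths and the Liouville measure}\label{s:liouville}

\subsection{The flow inside a chamber}

Let $G$ be a trivalent marked graph. For a turn $\tau=\{a,b\}$, with $c$ the third half-edge at its vertex, put
\[
u_\tau=\one_c-\one_a-\one_b,\qquad x_\tau(w)=\tfrac12(w_a+w_b-w_c).
\]
Thus $u_\tau$ is the change in edge lengths caused by folding $\tau$ at unit speed. Let
\[
K_G=\{w\in\RR^{E(G)}: x_\tau(w)\geq0\text{ for every turn }\tau\}.
\]

\begin{lem}\label{l:cone}
The convex cone generated by the vectors $w_\alpha$ is $K_G$.
\end{lem}

\begin{proof}
An immersed loop $\alpha$ takes the turn $\tau$ exactly $x_\tau(w_\alpha)$ times, so $w_\alpha\in K_G$. Conversely, $K_G$ is generated by vectors $w$ with even integer entries. Place $w_e$ strands along each edge $e$, and join $x_\tau(w)$ pairs of strands across each turn $\tau$. This writes $w$ as a sum of vectors $w_\alpha$.
\end{proof}

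The cotangent space of $\sigma_G$ at $\ell$ is $\RR^{E(G)}/\RR\one$. Each class has a unique representative with $\pair\ell w=1$, and we always use it. By \eqref{e:norm} and Lemma \ref{l:cone}, the dual unit ball is the polytope
\[
P_\ell=\{w\in K_G:\pair\ell w=1\}.
\]

\begin{df}[States]
A \emph{state} is a pair $s=(G,\tau)$, where $G$ is a chamber and $\tau$ is a turn of $G$. Put
\begin{align*}
C_s&=\{w: x_\tau(w)=0,\ x_{\tau'}(w)>0\text{ for all }\tau'\neq\tau\},\\
Z_s&=\{(\ell,w)\in\sigma_G\times C_s:\pair\ell w=1\}.
\end{align*}
The \emph{unit cotangent bundle} $\U$ is the disjoint union of the $Z_s$. Its \emph{Liouville measure} is $\mu=|\omega\wedge(d\omega)^{n-1}|/(n-1)!$, where $\omega=\sum_e w_e\,d\ell_e$.
\end{df}

The cone $C_s$ is nonempty: give $a,b,c$ the weights $2,2,4$, and every other edge the weight $3$. So the turns of a chamber correspond bijectively to the facets of $P_\ell$, and $\U$ omits only a null set of unit covectors.

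Since $\pair{\ell+u_\tau}{\one}=0$, the expression $\pair{\ell+u_\tau}{w}$ defines a linear function on the cotangent space. It equals $1$ on the facet $x_\tau=0$, so it is the dual norm on the cone over that facet. Hamilton's equations on $Z_s$ are therefore $\dot\ell=\ell+u_\tau$ and $\dot w=-w$. Their solution is
\begin{equation}\label{e:flow}
\ell(t)=e^t\big(\ell(0)+(1-e^{-t})u_\tau\big),\qquad w(t)=e^{-t}w(0).
\end{equation}
This is the fold of $\tau$, normalized to have volume one.

Followed backward, the orbit meets the wall $W(s)=G/c$. We may thus also describe a state as a pair $(W,\{a,b\})$, where $a,b$ are half-edges at the four-valent vertex of a wall $W$, and the blow-up splitting off $\{a,b\}$ is a chamber. Let $E(s)$ be the edge set of $W(s)$. Since $w_c=w_a+w_b$ on $C_s$, we regard $C_s$ as an open cone in $\RR^{E(s)}_{>0}$, and we put $Y_s=C_s\cap\mS$. Normalizing weights identifies $Z_s$ with $\sigma_G\times Y_s$. These are the coordinates used in Theorem B.

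\begin{lem}\label{l:coords}
Each point of $Z_s$ is obtained uniquely by flowing for time $t$ from $(\lambda,y/\pair\lambda y)$, where $\lambda\in\mS$ is a length function on $W(s)$, $y\in Y_s$, and $0<t<-\log(1-\min(\lambda_a,\lambda_b))$. In these coordinates,
\[
\mu=\pair\lambda y^{-n}\,d\lambda\,dy\,dt .
\]
\end{lem}

\begin{proof}
The first statement follows from \eqref{e:flow}. Put $w=y/\pair\lambda y$. Since $\pair{u_\tau}{w}=0$, we have $\omega=dt+\sum_ew_e\,d\lambda_e$. Hence $\mu=d\lambda\,dp\,dt$, where $p_i=w_i-w_n$ for $i<n$. The linear map $w\mapsto(p,\pair\lambda w)$ has determinant $|\lambda|=1$. So $dp$ assigns to a set of directions $n$ times the volume of the cone that it spans in $\{\pair\lambda\cdot\leq1\}$. The measure $\pair\lambda y^{-n}dy$ does the same.
\end{proof}

\subsection{Finiteness of the measure}

As for any Finsler metric, the Liouville measure of the unit covectors over a set is a fixed multiple of the symplectic volume of the dual unit balls over it. By the determinant computation just made, the image of $\mu$ in $\sigma_G$ has density proportional to
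\begin{equation}\label{e:HT}
V_G(\ell)=\operatorname{vol}\{w\in K_G:\pair\ell w\leq1\}.
\end{equation}

\begin{prop}\label{p:finite}
We have $\mu(\U/\Gamma)<\infty$. The part of $\U/\Gamma$ where some edge is shorter than $\eps$ has measure at most $C\eps^{1/2}$.
\end{prop}

\begin{proof}
It suffices to consider one chamber $G$. Let $H$ be a nonempty proper set of edges. Some vertex meets both $H$ and its complement. If $w\in K_G$ is supported in $H$, then one edge at this vertex has weight zero, so the other two have equal weights. Those two edges are distinct, because $G$ has no loop edge, and at least one of them is in $H$. This is a nontrivial linear relation. Hence the vectors of $K_G$ supported in $H$ span a space of dimension at most $\#H-1$.

Cut $K_G$ into finitely many simplicial cones. The cone with generators $w^1,\dots,w^{n+1}$ contributes a constant multiple of $\prod_i\pair\ell{w^i}^{-1}$ to $V_G(\ell)$. Number the edges so that $\ell_1\leq\dots\leq\ell_{n+1}$. Let $k_i$ be the largest index in the support of $w^i$, and order the generators so that $k_1\leq\dots\leq k_{n+1}$. By the first paragraph, $k_i\geq i+1$ for $i\leq n$. Since $\ell_{n+1}\geq1/(n+1)$, the contribution is at most $C/(\ell_2\cdots\ell_{n+1})$. Therefore
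\[
V_G(\ell)\leq C\,\frac{\min_e\ell_e}{\prod_e\ell_e}\leq C\,(\min_e\ell_e)^{1/2}\prod_e\ell_e^{\frac1{2(n+1)}-1}.
\]
The last product is integrable on $\sigma_G$, and both statements follow.
\end{proof}

\section{Constructing the flow}\label{s:flow}

\subsection{Crossing a wall}

Let $s=(G,\{a,b\})$ be a state, with third half-edge $c$. If $\lambda_a<\lambda_b$, then the orbit leaves $\sigma_G$ through the wall $W'=G/a$. We call $b$ the \emph{winner} and $a$ the \emph{loser}. We identify the edges of $W'$ with those of $W(s)=G/c$ by giving $\bar c$ the name $a$. Then $W'$ is obtained from $W(s)$ by sliding the half-edge $b$ along $a$. The fold $W(s)\to W'$ sends $b$ to the path $ab$ and every other edge to itself. The half-edges at the four-valent vertex of $W'$ are $\bar a$, $b$, and two more, $e$ and $e'$. The chamber $G$ is the blow-up $\bar ab|ee'$.

\begin{df}[Arrows and paths]
An \emph{arrow} $\theta\colon s\to s'$ consists of a choice of winner $b$ in the turn of $s$, together with a state $s'$ of the form $(W',\{b,e\})$ or $(W',\{b,e'\})$. We put $p(\theta)=\frac12$ if $W'$ is triple and $p(\theta)=1$ if $W'$ is double. We write $f_\theta\colon W(s)\to W(s')$ for the fold. Its transition matrix $M_\theta$ is the identity with an additional $1$ in position $(b,a)$.

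A \emph{path} is a sequence $\gamma=\theta_1\cdots\theta_k$ of consecutive arrows. Names of edges are carried along paths. If $\gamma$ starts at $s$, put
\[
p(\gamma)=\prod_ip(\theta_i),\quad M_\gamma=M_{\theta_1}\cdots M_{\theta_k},\quad X(\gamma)=M_\gamma\cdot\mS,\quad Y(\gamma)=M_\gamma^T\cdot Y_s .
\]
We call $\gamma$ \emph{positive} if $M_\gamma$ is positive. A \emph{translate} always means a $\Gamma$-translate.
\end{df}

Up to scale, an orbit that leaves $W(s)$ with lengths $\lambda$ and weights $w$ reaches $W'$ with lengths $M_\theta^{-1}\lambda$ and weights $M_\theta^Tw$. The next lemma shows that the arrows describe exactly the rule of \S\ref{ss:cot}.

\begin{lem}\label{l:wall}
Let $s'=(G',\tau')$ be a state, and let $G\neq G'$ be a chamber adjacent to $W=W(s')$. Exactly two arrows $\theta\colon s\to s'$ start at states $s$ of $G$. Their cones $M^T_\theta C_s$ are disjoint, lie in $C_{s'}$, and fill $C_{s'}$ up to a hyperplane. Moreover, $C_{s'}$ is disjoint from the cone of the other state of $G'$ with wall $W$.
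\end{lem}

\begin{proof}
Number the half-edges so that $G=12|34$, $G'=13|24$, and $\tau'=\{2,4\}$. Let $C_W$ be the set of positive weights on $W$ such that, at each vertex, each half-edge weighs less than the others together. In $C_{s'}$ the new edge has weight $w_2+w_4$, and the conditions at its other end are $|w_1-w_3|<w_2+w_4<w_1+w_3$. So
\[
C_{s'}=\{w\in C_W:(w_1-w_2)+(w_3-w_4)>0\}.
\]
The state $(W,\{1,3\})$ gives the opposite inequality, which proves the last statement.

The arrows from $G$ to $s'$ are the two in which the new edge of $G$ loses, to $2$ or to $4$. If it loses to $2$, then its weight is $w_1-w_2$, and the conditions at its other end are $|w_3-w_4|<w_1-w_2<w_3+w_4$. The other case is symmetric. So the two cones are
\[
\{w\in C_W:w_1-w_2>|w_3-w_4|\}\quad\text{and}\quad\{w\in C_W:w_3-w_4>|w_1-w_2|\}.
\]
They partition the part of $C_{s'}$ where $w_1+w_4\neq w_2+w_3$. Equality holds identically only for the rose with two petals, which is excluded since $r\geq3$.
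\end{proof}

Consequently, for each state $s$,
\begin{equation}\label{e:unity}
\sum_{\theta\text{ from }s}p(\theta)1_{X(\theta)}=1\ \text{ a.e.\ on }\mS,\qquad
\sum_{\theta\text{ into }s}p(\theta)1_{Y(\theta)}=1\ \text{ a.e.\ on }Y_s .
\end{equation}
The first identity is the definition of $p$, and the second is Lemma \ref{l:wall}.

\subsection{The space of orbits}

Let $\Xi$ be the set of triples $\xi=(\lambda,y,(\theta_i)_{i\in\mathbb Z})$, where $(\theta_i)$ is a bi-infinite path, and $\lambda\in X(\theta_0\cdots\theta_{k-1})$ and $y\in Y(\theta_{-k}\cdots\theta_{-1})$ for all $k\geq1$. We call $(\theta_i)$ the \emph{itinerary}. Its \emph{future} is $\theta_0\theta_1\cdots$ and its \emph{past} is $\cdots\theta_{-2}\theta_{-1}$. The map
\[
S\xi=(M_{\theta_0}^{-1}\cdot\lambda,\ M_{\theta_0}^T\cdot y,\ (\theta_{i+1})_i)
\]
is a bijection of $\Xi$. Let $[\gamma_-|\gamma_+]\subset\Xi$ be the set where the past ends with $\gamma_-$ and the future begins with $\gamma_+$. By \eqref{e:unity} and Kolmogorov's extension theorem, there is a unique measure $\nu$ on $\Xi$ whose restriction to each $[\gamma_-|\gamma_+]$ projects to
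\begin{equation}\label{e:nu}
p(\gamma_-)\,p(\gamma_+)\,\pair\lambda y^{-n}\,d\lambda\,dy\quad\text{on }X(\gamma_+)\times Y(\gamma_-).
\end{equation}
In particular, every finite path occurs with positive measure. By \S\ref{ss:PF}, $S$ preserves $\nu$.

\begin{df}[The geodesic flow]
Let $(\Omega,\Phi_t)$ be the suspension of $S$ under the roof $-\log|M_{\theta_0}^{-1}\lambda|$, with the measure $m=\nu\times dt$. Off the null set $\Xi\times\{0\}$, the coordinates of Lemma \ref{l:coords} define a map $\pi\colon\Omega\to\U$, and $\pi_*m=\mu$.
\end{df}

All of this is $\out$-equivariant, and $m(\Omega/\Gamma)<\infty$ by Proposition \ref{p:finite}. The roof is not bounded below, so we must check that the flow is complete.

\begin{prop}\label{p:complete}
Almost every orbit is defined for all real times.
\end{prop}

\begin{proof}
The time from $S^{-k}\xi$ to $\xi$ is $\log|M_{\theta_{-k}\cdots\theta_{-1}}\lambda|\geq\log(1+k\min_e\lambda_e)$, which tends to infinity. So, for $t>0$, the map $\Phi_{-t}$ is defined on all of $\Omega/\Gamma$. It is a measure-preserving bijection onto the set where $\Phi_t$ is defined. Since $m(\Omega/\Gamma)$ is finite, that set has full measure.
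\end{proof}

We discard the incomplete orbits. Then $\Phi_t$ is a flow preserving $m$.

For a state $s=(W,\tau)$, call a turn of $W$ \emph{legal} if it is not $\tau$. An immersed path or loop in $W$ is \emph{legal} if it takes only legal turns.

\begin{lem}\label{l:legal}
Each fold $f_\theta$ sends legal paths to legal paths. Each orbit projects to a geodesic fold line in $\ros$.
\end{lem}

\begin{proof}
The only turn inside the image of an edge is $\{\bar a,b\}$, which is legal. On half-edges, $f_\theta$ sends the winner $b$ to the loser $a$ and fixes all others. So a legal turn is sent to a pair of distinct half-edges, neither of which is $b$. This pair is legal, since the turn of the next state contains $b$.

Applying the construction of Lemma \ref{l:cone} to an even integer point of $C_s$ gives a legal loop in $W(s)$. Its images remain legal, so in time $t$ it is stretched by exactly $e^t$. The normalized fold maps over any time $t$ are $e^t$-Lipschitz. Hence the distance between two wall crossings is the time between them. The triangle inequality gives the same for all other pairs of times.
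\end{proof}

\section{Transitivity and recurrence}\label{s:rec}

\subsection{The directed graph of states}

\begin{prop}\label{p:trans}
For any states $s$ and $s'$, there is a path from $s$ to a translate of $s'$.
\end{prop}

\begin{proof}
Write $s\sim s'$ when such a path exists. This relation is reflexive and transitive. Each arrow $s\to s'$ occurs with positive measure, so Poincar\'e recurrence in $\Omega/\Gamma$ gives $s'\sim s$. Thus $\sim$ is an equivalence relation.

Let $e$ be an edge of a chamber $G$, and write $G$ as the blow-up $12|34$ of $W=G/e$. The state of $G$ whose turn is formed by $e$ and $2$ has an arrow to each of $(W,\{2,3\})$ and $(W,\{2,4\})$ that is a state.

Suppose that $W$ is triple. Applying this observation in all three chambers shows that $(W,\{i,j\})\sim(W,\{i,k\})$ for all distinct $i,j,k$. So all six states with wall $W$ are equivalent. Each turn of $G$ at an endpoint of $e$ gives one of these states or has an arrow to one. By Lemma \ref{l:triple}, it follows that the three turns at any vertex of any chamber give equivalent states.

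Now let $e$ be arbitrary. We may number the half-edges so that $14|23$ is a chamber. The turns that $e$ forms with $2$ and with $3$ lie at opposite ends of $e$, and both have arrows to $(W,\{2,3\})$. Since $G$ is connected, all states of $G$ are equivalent. Chambers sharing a wall are joined by an arrow, so Lemma \ref{l:gallery} finishes the proof.
\end{proof}

\begin{lem}\label{l:trap}
Let $s$ be a state, and let $H\subsetneq E(s)$ contain both edges of its turn. Then there is a path from $s$ whose winners and losers all lie in $H$, ending at a state whose turn has exactly one edge in $H$.
\end{lem}

\begin{proof}
Suppose that no path from $s$ reaches a turn with an edge outside $H$, and fix $e\notin H$. Then $e$ never wins, so $|M_\gamma^{-1}\lambda|\geq\lambda_e$ for every path $\gamma$ from $s$ and every $\lambda\in X(\gamma)$. An orbit starting at $s$ with lengths $\lambda$ then ends by time $-\log\lambda_e$. This contradicts Proposition \ref{p:complete}. So take a shortest path to a turn with an edge outside $H$. The other edge of that turn is the last winner, which lies in $H$.
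\end{proof}

Along an arrow, the map $q\mapsto M_\theta^Tq$ adds the entry of the winner to the entry of the loser.

\begin{cor}\label{c:pos}
Every state is the start of a positive path.
\end{cor}

\begin{proof}
The rows of $M_\gamma$ are the vectors $M_\gamma^T\one_e$, and their supports do not shrink when $\gamma$ is extended. Suppose that one of them has proper support $H$. By Lemma \ref{l:trap}, applied if necessary to $H$ or to its complement, we can extend $\gamma$ to a state whose turn has exactly one edge in $H$. Letting that edge win enlarges the support. Repeat.
\end{proof}

\subsection{Exponential recurrence}

Given a state $s$ and a positive vector $q\in\RR^{E(s)}$, consider the following Markov chain. If the turn is $\{a,b\}$, then $a$ loses with probability $q_a/(q_a+q_b)$, and otherwise $b$ loses. One of the arrows $\theta$ with this outcome is chosen uniformly, and $q$ is replaced by $M_\theta^Tq$. Let $P_{s,q}$ be the law of the resulting infinite path. It begins with $\gamma$ with probability
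\[
p(\gamma)\,N(q)/N(M_\gamma^Tq).
\]
By \eqref{e:cone} and \eqref{e:nu}, $P_{s,y}$ is the conditional law under $\nu$ of the future, given $s$ and $y$.

\begin{prop}\label{p:tails}
For each finite path $\beta$ there are $C,\delta>0$ with the following property, for all $s$, $q$, and $R>0$. With $P_{s,q}$-probability at least $1-CR^{-\delta}$, every initial segment $\gamma$ with $\|M_\gamma^Tq\|\geq R\|q\|$ contains a translate of $\beta$.
\end{prop}

\begin{proof}
Scale so that initially $\|q\|=1$. We keep the letter $q$ for the current vector, and call an edge $e$ \emph{heavy} if $q_e\geq1$.

\textbf{Step 1.} We claim that for each $K$ there are $K'$ and $\eps>0$ as follows. If $\|q\|\leq K$ and the set $H$ of heavy edges is proper, then with probability at least $\eps$ another edge becomes heavy while $\|q\|\leq K'$.

If both edges of the turn lie in $H$, follow the path of Lemma \ref{l:trap}. Its length can be bounded, since there are finitely many pairs $(s,H)$ modulo $\Gamma$. The entries of its winners and losers lie between $1$ and a constant $K_1=K_1(K)\geq K$, so it is followed with probability bounded below. We may therefore assume that the turn has an edge outside $H$ and that $\|q\|\leq K_1$.

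For an edge $e$, consider the process that equals $q_e$ until $e$ first wins, and zero from then on. When $e$ meets $b$, it changes from $q_e$ to $q_e+q_b$ with probability $q_e/(q_e+q_b)$, and otherwise to zero. So it is a nonnegative martingale. By the maximal inequality, with probability at least $\frac12$ no edge of $H$ reaches the value $2nK_1$ before it wins. Assume this event.

A winner belongs to the next turn. So, until an edge of $H$ wins, every turn has an edge outside $H$. When an edge of $H$ first wins, it beats such an edge and makes it heavy. Thus $\|q\|\leq 2nK_1$ at all times before a new edge becomes heavy. This must eventually happen, since each step increases $|q|$ by at least the initial value of $\min_eq_e$. One step at most doubles $\|q\|$, so the claim holds with $K'=4nK_1$.

\textbf{Step 2.} Apply Step 1 at most $n-1$ times. With probability bounded below, all entries of $q$ come to lie between $1$ and a constant. By Proposition \ref{p:trans}, some path of bounded length from the current state ends with a translate of $\beta$, and it is then followed with probability bounded below. So there are $K_0$ and $\eps_0>0$ such that, from any $(s,q)$, with probability at least $\eps_0$ a translate of $\beta$ is completed before $\|q\|$ has grown by a factor greater than $K_0$.

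Restart the chain each time $\|q\|$ has grown by a factor greater than $K_0$. That factor is at most $2K_0$. If $R>(2K_0)^i$, then the probability of failure is at most $(1-\eps_0)^i$.
\end{proof}

\begin{cor}\label{c:rec}
For almost every $\xi\in\Xi$:
\begin{enumerate}
\item both the future and the past contain infinitely many translates of every finite path;
\item the cones $M^T_{\theta_{-k}\cdots\theta_{-1}}\RR^n_{\geq0}$ shrink to the ray through $y$.
\end{enumerate}
\end{cor}

\begin{proof}
Along any infinite path, $\|M_\gamma^Ty\|\to\infty$. So, by Proposition \ref{p:tails}, almost every future contains a translate of a given path. Poincar\'e recurrence now gives (1). The cones in (2) are nested and contain $y$. Their Hilbert diameters tend to zero, by (1) applied to a positive path.
\end{proof}

\begin{rk}\label{r:lines}
The vector $u_\tau$ determines $\tau$, so the geodesic traced by an orbit determines its itinerary. By (2), it almost surely determines the weights as well. Up to a null set, $\Omega$ is thus a space of parametrized geodesics in $\ros$.
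\end{rk}

\section{Mixing}\label{s:mix}

\subsection{A section}

\begin{lem}\label{l:word}
For each finite path $\beta$ there is a path $\gamma_*=\gamma_1\gamma_2$, containing a translate of $\beta$, such that:
\begin{enumerate}
\item $\gamma_1$ and $\gamma_2$ are positive, and $p(\gamma_1)\leq\frac12$;
\item the stabilizer of $\gamma_*$ in $\Gamma$ is trivial;
\item in any path, occurrences of translates of $\gamma_*$ at different positions do not overlap.
\end{enumerate}
\end{lem}

\begin{proof}
An element fixing a path induces an automorphism of the initial wall that fixes every winning and losing half-edge. In a positive path every edge takes part, so the automorphism is trivial. Thus (1) implies (2).

Let $\mathcal D$ be the finite directed graph of $\Gamma$-orbits of states and arrows. It is strongly connected by Proposition \ref{p:trans}. Some vertex of $\mathcal D$ has two outgoing arrows. Indeed, double alternate edges of a cycle of length $2r-2$, and take a turn formed by a doubled edge and a single edge. One outcome leads to a double wall and the other to a triple wall. So we may choose a simple cycle $\zeta$ in $\mathcal D$ and an arrow $\theta$ of $\mathcal D$ not on $\zeta$.

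Let $\gamma_*$ be a lift of $\zeta^k$ followed by a path $\gamma'$. We choose $\gamma'$ to contain, in order, a translate of $\beta$, an arrow through a triple wall, and two positive paths, and to end with a lift of $\theta$. By Proposition \ref{p:trans} and Corollary \ref{c:pos}, this can be done with the length of $\gamma'$ bounded independently of $k$. Cutting between the two positive paths gives (1).

Take $k$ so large that $\zeta^k$ is longer than $\gamma'$. If (3) fails, then the image of $\gamma_*$ in $\mathcal D$ has a proper prefix equal to a suffix. This prefix ends with $\theta$, so it is longer than $\zeta^k$. Hence the suffix starts inside $\zeta^k$. The first arrow not on $\zeta$ then occurs earlier in the suffix than in the prefix, a contradiction.
\end{proof}

Fix such a path $\gamma_*$. The choice of $\beta$ matters only in \S\ref{s:count}. Let $s_*$ be the state between $\gamma_1$ and $\gamma_2$, and put
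\[
\Xi_*=[\gamma_1|\gamma_2],\qquad X=X(\gamma_2),\qquad Y=Y(\gamma_1).
\]
The sets $X$ and $Y$ are open convex polytopes, relatively compact in $\mS$. We give them the Hilbert norm of $\mS$. By (2), $\Xi_*$ embeds in $\Xi/\Gamma$. By Corollary \ref{c:rec}, the flow on $\Omega/\Gamma$ is, up to a null set, the suspension of its first return map to $\Xi_*$. Let $\rho$ be the first return time.

A \emph{return path} is a path $j$ from $s_*$ to a translate $s_*g$ such that the concatenation $\gamma_1\,j\,(\gamma_2g)$ begins with $\gamma_*$, ends with a later occurrence of $\gamma_*g$, and contains no other translate of $\gamma_*$. By (3), $j$ begins with $\gamma_2$ and ends with a disjoint copy of $\gamma_1g$. The element $g$ is unique, since $\gamma_1$ is positive. Let $J$ be the set of return paths.

We use $g$ to identify $E(s_*g)$ with $E(s_*)$. Then $M_j$ is a positive square matrix, $M_j\cdot X\subset X$, and $M_j^T\cdot Y\subset Y$. Both actions contract by a factor independent of $j$. Almost every point of $\Xi_*$ has a next return and a previous return, so \eqref{e:nu} gives
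\begin{equation}\label{e:cover}
\sum_{j\in J}p(j)1_{M_j\cdot X}=1\ \text{ a.e.\ on }X,\qquad \sum_{j\in J}p(j)1_{M_j^T\cdot Y}=1\ \text{ a.e.\ on }Y .
\end{equation}
We extend $M_j$ and $p(j)$ multiplicatively to words $\bj$ in the alphabet $J$.

The sets $M_j\cdot X$ overlap. To separate them, label by $0$ and $1$ the two arrows in each pair with the same source and the same winner. Almost every point $(\lambda,z)$ of $\Delta=X\times(0,1)$ then determines a future. It begins with $\gamma_2$. After that, $\lambda$ decides the winners, and the binary digits of $z$ decide the choices at triple walls. The set where the first return path is $j$ has the form $(M_j\cdot X)\times I_j$, where $I_j$ is a dyadic interval of length $p(j)\leq\frac12$. These sets partition $\Delta$ up to a null set.

Let $h_j\colon\Delta\to(M_j\cdot X)\times I_j$ be the product of the action of $M_j$ with the increasing affine map onto $I_j$. Define maps $T$ of $\Delta$ and $\widehat T$ of $\Delta\times Y$, and a function $\rho$ on $\Delta$, by
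\[
T(h_j(\lambda,z))=(\lambda,z),\quad \widehat T(h_j(\lambda,z),y)=(\lambda,z,M_j^T\cdot y),\quad \rho(h_j(\lambda,z))=\log|M_j\lambda| .
\]
By \S\ref{ss:PF} and \eqref{e:cover}, $\widehat T$ preserves $\pair\lambda y^{-n}d\lambda\,dz\,dy$. Given $\lambda$, the first branches taken by $T$ spell the word $\bj$ with probability $p(\bj)1_{M_\bj\cdot X}(\lambda)$, just as under $\nu$. So, after normalizing, the lengths, the weights, and the sequence of future return paths have the same joint law in $\Delta\times Y$ as in $\Xi_*$, and the two functions $\rho$ correspond.

\subsection{Proofs of Theorems A and B}

We use the following special case of \cite[Theorem 2.7]{AGY06}.

\begin{thm}[\cite{AGY06}]\label{t:AGY}
Let $\Delta$ and $Y$ be bounded open convex polytopes, with continuous Finsler norms comparable to the Euclidean ones. Let $T$ have countably many inverse branches $h_j\colon\Delta\to\Delta$, each a bi-Lipschitz $C^1$ diffeomorphism onto its image, whose images partition $\Delta$ up to a null set. Suppose that:
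\begin{enumerate}
\item the $h_j$ contract by a uniform factor, and the logarithms of their Jacobians are $C^1$ with uniformly bounded derivatives;
\item $\widehat T$ is a map of $\Delta\times Y$ over $T$ that contracts fibers by a uniform factor, and preserves a probability measure whose density is smooth and positive on the closure of $\Delta\times Y$;
\item $\inf\rho>0$, and the functions $\rho\circ h_j$ are $C^1$ with uniformly bounded derivatives;
\item $e^{\eps\rho}$ is integrable for some $\eps>0$;
\item $\rho$ is not of the form $\psi+\chi\circ T-\chi$, with $\psi$ constant on each $h_j(\Delta)$ and $\chi$ of class $C^1$.
\end{enumerate}
Then there are $C,\delta>0$ such that, in the suspension semiflow of $\widehat T$ under $\rho$, the correlation at time $t$ of functions $U_1,U_2$ is at most $Ce^{-\delta t}\|U_1\|_{C^1}\|U_2\|_{C^1}$ in absolute value.
\end{thm}

Here the $C^1$ norm is taken on the disjoint union of the regions under the roof over the sets $h_j(\Delta)\times Y$. The smooth disintegration required in \cite[Definition 2.5]{AGY06} follows from (2) by differentiating under the integral sign.

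\begin{lem}\label{l:hyp}
The maps $T$, $\widehat T$ and the function $\rho$ defined above satisfy \textup{(1)--(5)}.
\end{lem}

\begin{proof}
The Jacobian of $h_j$ is $p(j)|M_j\lambda|^{-n}$, and $\rho\geq\log n$ since $M_j$ is a positive integer matrix. So (1)--(3) follow from \S\ref{ss:PF} and the discussion above.

The Lebesgue measure of $h_j(\Delta)$ is a fixed multiple of the $P_{s_*,\one}$-probability of beginning with $j\,(\gamma_2g)$. These events are disjoint, and $j$ itself contains no translate of $\gamma_*$. By Proposition \ref{p:tails},
\begin{equation}\label{e:tail}
\sum_{\|M_j\|\geq R}\operatorname{Leb}(h_j(\Delta))\leq CR^{-\delta}.
\end{equation}
Since $e^\rho\leq n\|M_j\|$ on $h_j(\Delta)$, this gives (4).

Suppose that (5) fails. For a word $\bj$, let $h_\bj$ be the corresponding composition of branches, and let $y_\bj\in\mS$ be the Perron-Frobenius eigenvector of $M_\bj^T$. For each $k$, the function
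\[
\log|M_\bj^k\lambda|-\chi(\lambda,z)+\chi(h_\bj^k(\lambda,z))
\]
is constant on $\Delta$. Call $\bj$ \emph{interior} if $h_\bj(\Delta)$ is relatively compact in $\Delta$. In that case $h_\bj^k$ converges to a point of $\Delta$, and letting $k\to\infty$ shows that $\log\pair\lambda{y_\bj}-\chi(\lambda,z)$ is constant. So all interior words have the same eigenvector $y_0$.

Interior words exist, since the sets $h_\bj(\Delta)$ for long words of a given length are small and cover almost all of $\Delta$. If $\bj$ is interior, then so is $\bj\bi$ for every word $\bi$. Hence $y_0=y_{\bj\bi}$ lies in the closure of $M_\bi^T\cdot Y$ for every $\bi$. But for long words of a given length these sets are uniformly small and, by \eqref{e:cover}, cover almost all of $Y$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
In view of Propositions \ref{p:finite} and \ref{p:complete} and Lemma \ref{l:legal}, only mixing remains. Since $C^1$ functions are dense in $L^2$, the suspension of $\widehat T$ is mixing. Let $\mathcal F$ be the $\sigma$-algebra on $\Omega/\Gamma$ that forgets the itinerary before the last visit to $\Xi_*$. The semiflow that it defines is a factor of this suspension, so it is mixing. The $\sigma$-algebras $\Phi_t\mathcal F$ increase to the full $\sigma$-algebra as $t\to\infty$. Hence $\Phi_t$ is mixing.
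\end{proof}

\begin{proof}[Proof of Theorem B]
Assume that $\|F_i\|_\kappa\leq1$, and let $0<\eps<1$. Mollify $F_i$ at scale $\eps$ on each component of $\U$, cut it off near the walls, and average over finite stabilizers. This gives a $\Gamma$-invariant function $F_i'$, bounded by $C$ and with derivative bounded by $C/\eps$, that vanishes where some edge is shorter than $\eps$. By Proposition \ref{p:finite}, we can arrange that $\int|F_i-F_i'|\,d\bar\mu\leq C(\eps^\kappa+\eps^{1/2})$.

Pull $F_i'$ back to the suspension of $\widehat T$. Consider a point $(\lambda,z,y,t)$ over $h_j(\Delta)\times Y$. Suppose that by time $t$ it has completed the initial segment $\gamma$ of $j$, and is folding the turn $\tau$. By \eqref{e:flow}, its lengths and normalized weights are
\[
e^tM_\gamma^{-1}\lambda+\big(e^t|M_\gamma^{-1}\lambda|-1\big)u_\tau\qquad\text{and}\qquad M_\gamma^T\cdot y .
\]
We have $e^t\leq n\|M_j\|$, and the entries of $M_\gamma^{-1}$ are bounded by $C\|M_j\|^{n-1}$ in absolute value. Since $F_i'$ vanishes near the walls, its pullback is $C^1$ over $h_j(\Delta)\times Y$, with norm at most $C\eps^{-1}\|M_j\|^n$.

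Let $U_i$ equal this pullback where $\|M_j\|\leq1/\eps$, and zero elsewhere. By \eqref{e:tail}, the discarded part of the suspension has measure at most $C\eps^{\delta'}$ for some $\delta'>0$. By Theorem \ref{t:AGY}, the correlation of $F_1$ and $F_2$ at time $t$ is at most
\[
C\big(\eps^\kappa+\eps^{1/2}+\eps^{\delta'}+\eps^{-2n-2}e^{-\delta t}\big).
\]
Take $\eps=e^{-\delta t/(4n+4)}$.
\end{proof}

\section{Counting closed geodesics}\label{s:count}

A closed orbit $o$ comes from a point $\xi=(\lambda,y,(\theta_i))$ with $S^k\xi=\xi\varphi$ for some $\varphi\in\Gamma$, where $k\geq1$ is least. Put $\gamma=\theta_0\cdots\theta_{k-1}$ and $p(o)=p(\gamma)=2^{-\br(o)}$. Let $M$ be the matrix $M_\gamma$, with its rows and columns identified by means of $\varphi$. Then
\[
M\lambda=\Lambda\lambda\quad\text{and}\quad M^Ty=\Lambda y,\qquad\text{where }\Lambda=e^{\len(o)}>1 .
\]

\subsection{Closed orbits that avoid a path}

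\begin{lem}\label{l:irred}
The matrix $M$ is irreducible, and $\|y\|\leq\Lambda^{n-1}\min_ey_e$.
\end{lem}

\begin{proof}
Suppose that $H$ is a nonempty proper set of edges with $M_{ee'}=0$ whenever $e\in H$ and $e'\notin H$. Computing $\Lambda\sum_{e\in H}y_e\lambda_e$ from each of the two eigenvector equations shows that also $M_{e'e}=0$. So $M$ is block diagonal. Repeat the period until the edge names carried along the path agree with those given by the corresponding power of $\varphi$. That power of $M$ is a product of matrices $M_\theta$, and it dominates each factor. So the winner and loser of each arrow lie in the same block. Since a winner belongs to the next turn, this is the same block for every arrow. The power of $M$ is then the identity on the other block, contradicting $\Lambda>1$.

If $M_{ee'}\geq1$, then $y_e\leq\Lambda y_{e'}$. The inequality now follows from irreducibility.
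\end{proof}

\begin{prop}\label{p:avoid}
Let $\beta$ be a finite path. For some $\delta>0$, the closed orbits of length at most $L$ whose itineraries contain no translate of $\beta$ satisfy $\sum p(o)\leq Ce^{(n-\delta)L}$.
\end{prop}

\begin{proof}
It suffices to bound the sum over such orbits with $R<\Lambda\leq2R$, where $R\geq1$.

We first choose a starting point on each orbit. Follow the unnormalized weights $M^T_{\theta_0\cdots\theta_{i-1}}y$. Suppose that every winner is lighter than the edge it beats. A winner keeps its weight and belongs to the next turn, so the weights of successive winners never increase. This is impossible, since they are multiplied by $\Lambda$ in each period. We may therefore choose $\xi$ so that, just before the last arrow of $\gamma$, the winner weighs at least as much as the loser. We also take the initial state $s$ in a fixed finite set of representatives modulo $\Gamma$.

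Round each entry of $y/\|y\|$ up to a power of $2$, and call the result $q$. By Lemma \ref{l:irred}, at most $C(\log2R)^n$ pairs $(s,q)$ occur. Fix one, and let $\mathcal A$ be the set of paths $\gamma$ that arise from it. Each $\gamma\in\mathcal A$ comes from boundedly many orbits, since stabilizers of states are finite and $(\gamma,\varphi)$ determines $\lambda$ and $y$ by irreducibility. Rounding changes all weights along $\gamma$ by a factor between $1$ and $2$, so
\begin{equation}\label{e:pinned}
(R/2)^n\leq\frac{N(M_\gamma^Tq)}{N(q)}\leq(4R)^n,\qquad\|M_\gamma^Tq\|\geq\frac R2\|q\| .
\end{equation}
For the same reason, the last arrow of $\gamma$ multiplies $N$ by at least $\frac32$. Since $N$ increases along paths, \eqref{e:pinned} shows that an infinite path has only boundedly many initial segments in $\mathcal A$. Hence, by Proposition \ref{p:tails},
\[
(4R)^{-n}\sum_{\gamma\in\mathcal A}p(\gamma)\leq\sum_{\gamma\in\mathcal A}P_{s,q}(\text{the path begins with }\gamma)\leq CR^{-\delta}.
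\]
The total is at most $C(\log2R)^nR^{n-\delta}$. Sum over $R=1,2,4,\dots$ and decrease $\delta$.
\end{proof}

\subsection{Principal axes}

The use of a sequence of folds that rules out Nielsen paths is due to Pfaff \cite{Pfa13}; see also \cite{KP18}. Here the triple walls provide such a sequence.

\begin{prop}\label{p:principal}
There is a finite path $\beta$ with the following property. If the itinerary of a closed orbit $o$ contains a translate of $\beta$, then $\varphi$ is a principal fully irreducible with stretch factor $e^{\len(o)}$, and $o$ is the projection of its axis. Distinct such orbits give elements that are not conjugate in $\Gamma$.
\end{prop}

\begin{proof}
Start with a positive path $\beta_0$ from a state $s=(G,\tau)$, and put $W=W(s)$. There is an $\eps>0$ such that all entries of all points of $X(\beta_0)$ are at least $\eps$. Let $\mathcal N$ be the finite set of immersed edge paths in $W$ with at most $2/\eps+2$ edges and exactly one illegal turn.

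Say that a path $\eta$ in $W$ with one illegal turn \emph{survives} a sequence of folds if its tightened image is not legal. By Lemma \ref{l:legal}, this image is a concatenation of at most two legal paths, and once legal it stays legal. Two arrows with the same source and winner have the same fold map, but their targets have different illegal turns. So $\eta$ survives at most one of them. By Lemma \ref{l:triple} and Proposition \ref{p:trans}, such a pair of arrows can be reached from every state. Treating the members of $\mathcal N$ one at a time, we extend $\beta_0$ to a path $\beta$ that none of them survives.

Now choose $\xi$ on $o$ with future beginning with $\beta$. The folds of one period compose to a map $f\colon W\to W$ representing $\varphi$. Its transition matrix is $M$, which has a positive power. By Lemma \ref{l:legal}, $f$ is a train track map whose only illegal turn is $\tau$. Each of the $2r-3$ vertices of $W$ therefore has three gates. They are all periodic, since each fold is a bijection on vertices.

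Suppose that $f$ has a periodic Nielsen path $\eta=\bar\alpha_1\alpha_2$ as in \S\ref{ss:tt}(1), of period $i$. It survives forever. Give $W$ the metric $\lambda$ and fold without rescaling. At a fold with winner $b$ and loser $a$, the images of the two legs share the edge $a$ and nothing more, since no edge image begins with $b$. So the tightened path loses twice as much length as the graph loses volume. After $i$ periods, both quantities have been multiplied by $\Lambda^{-i}$. It follows that $\eta$ has length $2$. Extending $\eta$ to an edge path gives a member of $\mathcal N$ that survives $\beta$, a contradiction.

For an edge $e$, the crossing vector of $f^i(e)$ is $(M^T)^i\one_e$, which is asymptotic to a positive multiple of $\Lambda^iy$. This legal path lifts to an immersed path in $G$ that does not take $\tau$. The lift takes any other turn $\tau'$ a number of times equal to $x_{\tau'}((M^T)^i\one_e)+O(1)$. Since $y\in C_s$, it takes all such turns when $i$ is large. So the local Whitehead graph at each trivalent vertex of $W$ is a triangle. At the four-valent vertex, let $\tau=\{a,b\}$ and let $e_1,e_2$ be the other half-edges. Then $e_1$ is joined to $e_2$, each of $a,b$ is joined to one of $e_1,e_2$, and each of $e_1,e_2$ is joined to one of $a,b$. This graph is connected, and it becomes a triangle when $a$ and $b$ are identified.

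By \S\ref{ss:tt}, $\varphi$ is a principal fully irreducible, its stretch factor is $\Lambda$, and the orbit of $\xi$ traces its axis. If two such closed orbits give conjugate elements, then they have lifts that trace the same axis. These lifts have the same itinerary (Remark \ref{r:lines}), and hence the same eigenvectors $\lambda$ and $y$. So the orbits coincide.
\end{proof}

\subsection{Proof of Theorem C}

By Corollary \ref{c:rec}(2), and because the cones $C_s$ are open, there is a path $\beta'$, ending at some state $s$, such that $M_{\beta'}^T$ maps every nonzero nonnegative vector into $C_s$. Choose $\gamma_*$ in Lemma \ref{l:word} to contain translates of $\beta'$ and of the path of Proposition \ref{p:principal}. By Propositions \ref{p:avoid} and \ref{p:principal}, it suffices to prove the asymptotic formula for the closed orbits that meet $\Xi_*$.

Each nonempty word $\bj$ in $J$ determines a periodic point $\xi_\bj\in\Xi_*$, whose lengths and weights are the Perron-Frobenius eigenvectors of $M_\bj$ and $M_\bj^T$. The presence of $\beta'$ ensures that its weights lie in the open cones $C_s$. Every periodic point of the return map arises in this way. Let $e^{t_\bj}$ be the eigenvalue, and put
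\[
\wt(\bj)=p(\bj)e^{-nt_\bj}.
\]
Let $[\bj]\subset\Xi_*$ be the set where the next return paths spell $\bj$, and let $\rho_\bj$ be the time taken on this set to complete $\bj$.

\textbf{Step 1: Distortion.} There are numbers $\eps_k\to0$, for $k\geq0$, such that if $\bv$ has length $k$ and $\bj$ begins with $\bv$, then
\begin{equation}\label{e:dist}
e^{-\eps_k}\leq\frac{\nu[\bj\bv]}{\wt(\bj)\,\nu[\bv]}\leq e^{\eps_k},\qquad|\rho_\bj-t_\bj|\leq\eps_k\ \text{ on }[\bj\bv].
\end{equation}
Indeed, by \eqref{e:nu},
\[
\nu[\bv]=p(\gamma_*)p(\bv)\int_{M_\bv\cdot X}Q(\lambda)\,d\lambda,\qquad\text{where }Q(\lambda)=\int_Y\pair\lambda y^{-n}dy .
\]
The Hilbert diameter of $M_\bv\cdot X$ is bounded, and tends to zero uniformly as $k\to\infty$. This set contains $M_{\bj\bv}\cdot X$ and the eigenvector of $M_\bj$. So on it $\log Q$ is constant, and $\log|M_\bj\lambda|$ equals $t_\bj$, up to errors of at most $n$ times that diameter. Changing variables by $M_\bj$, whose Jacobian is $|M_\bj\lambda|^{-n}$, gives \eqref{e:dist}. Increasing the $\eps_k$, we may also assume that $\rho$ varies by at most $\eps_k$ on $[\bv]$ when $k\geq1$.

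\textbf{Step 2: Mixing.} For $0<a<1$ put $\psi_a(t)=\max(a-|t|,0)$ and
\[
\Sigma_a(\bv,t)=\sum_{\bj\text{ beginning with }\bv}\wt(\bj)\,\psi_a(t_\bj-t).
\]
Recall that $\rho\geq\log n>1$. By the case $k=0$ of \eqref{e:dist}, we have $\wt(\bj)\leq C\nu[\bj]$, and the sets $[\bj]$ with $|t_\bj-t|\leq1$ cover each point a bounded number of times. Hence
\begin{equation}\label{e:dom}
\Sigma_a(\bv,t)\leq C\nu[\bv]\qquad\text{for all }\bv\text{ and }t .
\end{equation}

Let $B$ be the flow box $[\bv]\times[0,a)$, and put $V=m(\Omega/\Gamma)=\int_{\Xi_*}\rho\,d\nu$. For large $t$,
\[
m(B\cap\Phi_{-t}B)=\sum_{\bj\text{ beginning with }\bv}\ \int_{[\bj\bv]}\psi_a(\rho_\bj-t)\,d\nu,
\]
because the proper prefixes of $\bv$ take bounded time. By Theorem A, the left side tends to $a^2\nu[\bv]^2/V$. For large $k$, apply this with $a\pm\eps_k$ in place of $a$, and use \eqref{e:dist}. We find that all limit points of $\Sigma_a(\bv,t)$, as $t\to\infty$, lie between
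\[
e^{-\eps_k}(a-\eps_k)^2\,\nu[\bv]/V\qquad\text{and}\qquad e^{\eps_k}(a+\eps_k)^2\,\nu[\bv]/V .
\]

Multiply by a value of $\rho$ on $[\bv]$ and sum over the words $\bv$ of length $k$. By \eqref{e:dom} and the integrability of $\rho$, the sum is dominated uniformly in $t$. Words $\bj$ shorter than $k$ are left out. Their contribution to the sum below is at most $C\int\rho\,d\nu$, taken over the set where $k$ returns last at least $t-C$, and this tends to zero as $t\to\infty$. Letting $k\to\infty$, we obtain
\begin{equation}\label{e:renewal}
\lim_{t\to\infty}\sum_\bj\rho(\xi_\bj)\wt(\bj)\,\psi_a(t_\bj-t)=a^2=\int_\RR\psi_a .
\end{equation}
By \eqref{e:dom} with $k=1$, the sum is also bounded in $t$.

\textbf{Step 3: From words to orbits.} Consider the words $\bj$ that go exactly $i$ times around a closed orbit $o$. There is one for each visit of $o$ to $\Xi_*$, so the numbers $\rho(\xi_\bj)$ add up to $\len(o)$. Each of these words has $t_\bj=i\len(o)$ and $\wt(\bj)=(p(o)e^{-n\len(o)})^i$. Define a measure on $\RR$ by
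\[
\upsilon=\sum_{o\text{ meeting }\Xi_*}\len(o)\,p(o)\,e^{-n\len(o)}\,\delta_{\len(o)} .
\]
It accounts for the terms of \eqref{e:renewal} with $i=1$, so it gives uniformly bounded mass to intervals of length one. The terms with $i\geq2$ therefore contribute $O(te^{-nt/2})$. Linear combinations of translates of the $\psi_a$ approximate every continuous compactly supported function. Hence $\upsilon([t,t+a])\to a$ as $t\to\infty$, for every $a>0$. It follows that
\[
\sum_{\substack{o\text{ meeting }\Xi_*\\ \len(o)\leq L}}p(o)=\int_1^L\frac{e^{nt}}t\,d\upsilon(t)\sim\frac{e^{nL}}{nL}.
\]
Since $n=3r-4$, this proves Theorem C. \qed

\section{Appendix: The volume of unreduced Outer Space}\label{s:app}

Lemma \ref{l:cone} holds for every trivalent graph. So \eqref{e:HT} gives, up to a constant, the Holmes--Thompson density on every top-dimensional simplex of $\os$.

\begin{prop}
For a trivalent graph $G$, the simplex $\sigma_G$ has finite Holmes--Thompson volume if and only if $G$ has no loop edge. In particular, $\os/\out$ has infinite volume.
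\end{prop}

\begin{proof}
The proof of Proposition \ref{p:finite} used only the absence of loop edges. Conversely, if $e$ is a loop edge, then $\one_e\in K_G$. Since $\one$ is an interior point of $K_G$, there is a simplicial cone of full dimension in $K_G$ with $\one_e$ among its generators. This cone contributes at least a constant multiple of $1/\ell_e$ to $V_G(\ell)$, and $1/\ell_e$ is not integrable on $\sigma_G$.
\end{proof}

\end{document}
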